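\documentclass{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{A Superpolynomial Lower Bound for\\ Limited-Memory Fixed-Point Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
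\maketitle

\begin{abstract}
Two kinds of algorithms find an $\varepsilon$-approximate fixed point of a nonexpansive operator on $\R^d$. Accelerated methods such as the Halpern iteration store a few vectors and use $O(1/\varepsilon)$ evaluations. Cutting-plane methods store a matrix and use a number of evaluations polynomial in $d$ and $\log(1/\varepsilon)$. We prove that no algorithm has both advantages. Let $\delta\in(0,1)$ and $\varepsilon=d^{-\kappa}\ge 2^{-d}$, with $\kappa$ sufficiently large. Every randomized algorithm that has $d^{2-\delta}\log(1/\varepsilon)$ bits of memory, and holds its query points there in binary, needs $d^{\Omega(\delta^2\log\kappa)}$ evaluations. Thus, under this memory limit, polynomially many evaluations suffice exactly when they suffice for the Halpern iteration. At higher accuracy, the memory used by cutting-plane methods is necessary up to a factor $d^{o(1)}$. The hard operator is a multiscale affine map plus a random Lipschitz field. The field conceals each scale until the algorithm has resolved the preceding one, so that the costs of the scales multiply.

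\medskip\noindent
\textbf{Keywords\ } Fixed-point problems $\cdot$ Oracle complexity $\cdot$ Limited memory $\cdot$ Lower bounds $\cdot$ Monotone operators

\smallskip\noindent
\textbf{Mathematics Subject Classification\ } 47H09 $\cdot$ 47J26 $\cdot$ 68Q17 $\cdot$ 68Q25 $\cdot$ 90C60
\end{abstract}

\section{Introduction}

Let $\cT_d$ be the class of operators $T\colon\R^d\to\R^d$ that are nonexpansive in the Euclidean norm and have a fixed point in the unit ball. Given evaluations of $T\in\cT_d$, we wish to
\begin{equation}\label{eq:problem}
\text{find } x\in\R^d \quad\text{such that}\quad \norm{x-Tx}\le\varepsilon .
\end{equation}
When the dimension is unrestricted, the deterministic complexity of \eqref{eq:problem} is known exactly. The Optimal Halpern Method (OHM) attains residual $2/N$ with $N$ evaluations \cite{Lieder,Kim}, and no method does better if $d\ge 2N-2$ \cite{ParkRyu}. All fixed-step methods with this guarantee were characterized in \cite{YRG}. Yoon and Grimmer \cite{YG} described the extremal ones, and designed new optimal methods that store two, or $O(\log N)$, past vectors.

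For $N\gg d$ these methods are far from optimal, because cutting-plane methods solve \eqref{eq:problem} with a number of evaluations polynomial in $d$ and $\log(1/\varepsilon)$ \cite{STW,HKS}. Such guarantees have recently been extended to other $\ell_p$ norms \cite{CLY,HLSW,DFZ,Lp,Fearnley}. However, a cutting-plane method stores about $d$ vectors. Practical schemes such as limited-memory Anderson acceleration store far fewer and choose their coefficients adaptively. This raises a basic question: can any method with substantially fewer than $d$ stored vectors converge at a cutting-plane rate, even if it is allowed an arbitrary polynomial slowdown?

We show that the answer is no (Table~\ref{tab}). To our knowledge, this is the first superpolynomial trade-off between memory and evaluations for nonexpansive or monotone operators.

\begin{table}[h]
\centering
\caption{Memory and evaluations for \eqref{eq:problem} with $\varepsilon=d^{-\kappa}$ and $C_\delta\le\kappa\le d/\log d$.}
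\label{tab}
\smallskip
\begin{tabular}{lll}
\toprule
Algorithm & Memory in bits & Evaluations\\
\midrule
OHM & $O(d\log(1/\varepsilon))$ & $O(d^{\kappa})$\\
Ellipsoid method & $O(d^2\log(1/\varepsilon))$ & $O(\kappa d^2\log d)$\\
Every algorithm (Theorem~\ref{thm:main}) & at most $d^{2-\delta}\log(1/\varepsilon)$ & more than $d^{\delta^2(\log\kappa)/400}$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Main contributions and organization.}
After the background in Section~\ref{sec:background}, the argument has three parts.
\begin{itemize}
\item \textbf{Section~\ref{sec:hard}.} We state the lower bound (Theorem~\ref{thm:main}) and construct the hard operator. It has $\Theta(\delta\log\kappa)$ levels, each carrying a hidden matrix, and a random field that masks them.
\item \textbf{Section~\ref{sec:reads}.} We show that evaluations of the operator can be simulated from matrix--vector products with any one hidden matrix (Lemma~\ref{lem:sim}). A product is needed only when two queries differ by an approximate null vector of the preceding level. We also show that few products yield far fewer approximate null vectors (Lemma~\ref{lem:krylov}).
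\item \textbf{Section~\ref{sec:compose}.} We compose these facts across levels. Because the memory is too small to retain the null vectors, each level multiplies the cost by $d^{\Omega(\delta)}$.
\end{itemize}
The Gaussian computations are placed in the appendices.

\section{Background and prior results on limited-memory algorithms}\label{sec:background}

\subsection{Basic definitions and notations}

Logarithms are in base $2$, matrix norms are spectral, and $C$ denotes absolute constants. We write $P_V$ for the orthogonal projection onto a subspace $V$. The volume $\vol(w_1,\dots,w_k)$ is the square root of the Gram determinant, and equals $1$ for $k=0$. It is the product of the distances from each $w_i$ to the span of its predecessors. Hence the volume of a list is at most the product of the volumes of the parts in any partition of the list.

\begin{definition}\label{def:alg}
Let $\cX_B=(2^{-B}\mathbb Z\cap[-2^B,2^B])^d$. An \emph{$(M,B,N)$-algorithm} has a random seed $\omega$ and states $s_t\in\{0,1\}^M$, with $s_0$ fixed. For $t=1,\dots,N$ it computes
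\[
x_t=Q_t(\omega,s_{t-1})\in\cX_B,\qquad s_t=U_t(\omega,s_{t-1},Tx_t),
\]
where $Q_t,U_t$ are arbitrary measurable maps. It \emph{succeeds} if $\norm{x_N-Tx_N}\le\varepsilon$.
\end{definition}

This is the model of Woodworth and Srebro \cite{WS}, with a bound on the precision of the queries. The answers $Tx_t$ are exact. The seed, the time index and all computation between evaluations are free.

\subsection{Upper bounds}

Both statements below are standard. We include the proofs to account for the bits.

\begin{proposition}\label{prop:upper}
Let $d\ge2$, $\varepsilon\le1/d$ and $L=\log(1/\varepsilon)$. There are deterministic algorithms with $B=O(L)$ that succeed on all of $\cT_d$, with \textup{(a)} $M=O(dL)$ and $N=O(1/\varepsilon)$, and with \textup{(b)} $M=O(d^2L)$ and $N=O(d^2L)$.
\end{proposition}

\begin{proof}
(a) OHM is $x_1=0$, $x_{t+1}=\frac{t}{t+1}Tx_t$. It satisfies $\norm{x_t}\le2$ and $\norm{x_N-Tx_N}\le 2/N$ \cite{Lieder}. Rounding each iterate with error at most $\tau$ moves $x_N$ by at most $N\tau$. Take $N=\lceil4/\varepsilon\rceil$ and $\tau=\varepsilon/(4N)$.

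(b) Let $y_\star$ be a fixed point in the unit ball and $g=x-Tx$. Nonexpansiveness gives $\ip{g}{x-y_\star}\ge\norm g^2/2$. If $\norm g>\varepsilon$, the halfspace $\{z:\ip{g}{x-z}\ge0\}$ therefore contains the ball of radius $\varepsilon/2$ about $y_\star$.

Let $E_0$ be the ball of radius $2$ about $0$, and start with $E=E_0$. Query the center of $E$, and keep $E$ forever if its residual is at most $\varepsilon$. Otherwise pass to the smallest ellipsoid containing the intersection of $E$, $E_0$ and the halfspace. The volume is multiplied by at most $e^{-1/(2d+2)}$. By John's theorem, the new center is in $E_0$ and the new semi-axes lie in $[\varepsilon/2,2d]$. So we can round outward to $O(L)$ bits per entry while increasing the volume by a factor at most $e^{1/(4d+4)}$. There are $O(d^2L)$ cuts.
\end{proof}

\subsection{Known lower bounds}

Woodworth and Srebro \cite{WS} asked how memory affects the oracle complexity of convex minimization. Marsden, Sharan, Sidford and Valiant \cite{MSSV} proved that $d^{1.25-\delta}$ bits force $\widetilde\Omega(d^{1+4\delta/3})$ queries. With $d^{2-\delta}$ bits, deterministic algorithms need $\widetilde\Omega(d^{1+\delta/3})$ queries \cite{BZJ} and randomized algorithms need $d^{1+\delta/6-o(1)}$ \cite{ChenPeng}. These bounds are polynomial in $d$.

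The closest result is Blanchard's \cite{Blanchard}. For convex feasibility with limited memory, he proves lower bounds that are powers of $1/\varepsilon$. There, the oracle may return any separating hyperplane. A nonexpansive operator supplies separating hyperplanes too, but every pair of its answers is tied by an inequality. Lower bounds for feasibility therefore do not imply lower bounds for \eqref{eq:problem}.

\section{The lower bound and the hard operator}\label{sec:hard}

\subsection{Statement and consequences}

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there is $C_\delta$ with the following property. Let $d\ge2$ and $\varepsilon=d^{-\kappa}$, where $C_\delta\le\kappa\le d/\log d$. Suppose that
\[
M\le d^{2-\delta}\log(1/\varepsilon),\qquad \max\{N,B\}\le d^{\delta^2(\log\kappa)/400}.
\]
Then for every $(M,B,N)$-algorithm there is a contraction $T\in\cT_d$ on which it succeeds with probability at most $1/10$.
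\end{theorem}

If the query is held in memory as an ordinary binary expansion, then we may take $B\le M\le d^3$, and the condition on $B$ is automatic for large $C_\delta$. At $\varepsilon=2^{-d}$, the theorem says that $d^{3-\delta}$ bits force $d^{\Omega(\delta^2\log d)}$ evaluations, whereas $O(d^3)$ bits allow $O(d^3)$ evaluations.

\begin{corollary}\label{cor:dichotomy}
Fix $\delta\in(0,1)$ and let $\varepsilon(d)\in[2^{-d},1/d]$. Algorithms with $M=O(d^{2-\delta}\log(1/\varepsilon))$ and $B,N\le d^{O(1)}$ that succeed with probability at least $1/2$ on every $T\in\cT_d$ exist if and only if $1/\varepsilon\le d^{O(1)}$.
\end{corollary}

\begin{proof}
If $\kappa$ is bounded, use Proposition~\ref{prop:upper}(a). Otherwise apply Theorem~\ref{thm:main}, with $\delta/2$, along a sequence of dimensions on which $\kappa\to\infty$.
\end{proof}

The operator $I-T$ is monotone and $2$-Lipschitz, and $(I+T)/2$ is the resolvent of a maximally monotone operator. So the theorem also applies to Lipschitz monotone equations and to proximal point methods.

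\subsection{Parameters and hidden matrices}

For the rest of the paper we assume the hypotheses of Theorem~\ref{thm:main}, and set
\begin{gather*}
K=\Big\lfloor\frac{\delta\log\kappa}{20}\Big\rfloor,\qquad n=\Big\lfloor\frac{d-1}{K}\Big\rfloor,\qquad b=\frac{\log(1/\varepsilon)}{12\cdot2^K},\qquad \Lambda=2^b,\\
q=\lceil d^{1-\delta/4}\rceil,\qquad m=\lfloor d^{\delta/9}\rfloor .
\end{gather*}
We take $C_\delta$ large. The notation $o(1)$ refers to $\kappa\to\infty$ with $\delta$ fixed, uniformly in $d\ge\kappa$. Then
\begin{equation}\label{eq:params}
K\ge2,\qquad 2^K\le d^{\delta/20},\qquad \max\{N,B\}\le m^{K-1}\le d^K,\qquad \sqrt n\le 2q\le n/100 .
\end{equation}
We write $\poly$ for any quantity bounded by $d^{CK}$. Since $b/(K\log d)=\kappa/(12K2^K)\to\infty$, the number $\Lambda$ exceeds any fixed $\poly$.

Draw the following matrices independently. For $j<K$, let $A_j=G_jR_j$, where $G_j$ is an $n\times n$ standard Gaussian matrix and $R_j$ consists of the first $n$ rows of a Haar orthogonal $d\times d$ matrix. Let $A_K$ be standard Gaussian with $n_K=d-1-(K-1)n\ge n$ rows and $d$ columns. Stacking all of them gives $A\in\R^{(d-1)\times d}$. Let $\nu$ be a unit vector in $\ker A$. We write $A_{<j}$ for the stack of $A_1,\dots,A_{j-1}$, with $A_0=A_{<1}=0$.

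Call the draw \emph{regular} if the following hold:
\begin{itemize}
\item the singular values of every $G_j$ lie in $[d^{-2},d]$, and $\norm{A_K}\le d$;
\item all $d-1$ singular values of $A$ are at least $d^{-5}$, and $|\nu_1|\ge d^{-2}$;
\item every $A_j$ with $j\ge1$ is injective on the finite set $\cX_B$.
\end{itemize}

\begin{lemma}\label{lem:regular}
The draw is regular with probability $1-o(1)$.
\end{lemma}

\begin{proof}
A $k\times k$ standard Gaussian matrix has $\Prob(\sigma_{\min}\le t)\le2.35\,t\sqrt k$ \cite{SST}. A standard Gaussian matrix with at most $d$ rows and columns has norm above $2\sqrt d+t$ with probability at most $e^{-t^2/2}$ \cite{DS}. Since $K\le\log d$, this gives the first item.

Realize $R_j=(Y_jY_j^\tp)^{-1/2}Y_j$ with $Y_j$ standard Gaussian. Then $A$ is a block diagonal matrix times a $(d-1)\times d$ standard Gaussian matrix. With probability $1-o(1)$, the singular values of these factors are at least $d^{-3}$ and $d^{-2}$, respectively. Up to sign, $\nu$ is uniform on the sphere, so $\Prob(|\nu_1|<d^{-2})=O(d^{-3/2})$. The last item holds almost surely.
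\end{proof}

The levels receive the weights
\[
\gamma=\varepsilon^{1/3}=\Lambda^{-2^{K+2}},\qquad \gamma_j=\gamma\,\Lambda^{2^{K+3-j}-4}\quad(1\le j\le K).
\]
They decrease from $\gamma_1=\Lambda^{-4}$ to $\gamma_K=\gamma\Lambda^4$, and satisfy
\begin{equation}\label{eq:scales}
\gamma_j^2=\Lambda^{-4}\gamma\,\gamma_{j-1}\qquad(2\le j\le K).
\end{equation}
With $D=2d-1$, define
\[
\Gamma x=(\gamma_1A_1x,\dots,\gamma_KA_Kx,\gamma x)\in\R^D .
\]
For a regular draw, $\gamma\norm x\le\norm{\Gamma x}\le\norm x/4$.

\subsection{A masking field}

An affine operator hides nothing, since differences of its values return the columns of its matrix on demand. To spoil such finite differences, we add a field that is random at every scale the algorithm can use.

Normalize Lebesgue measure on $\R^D$ so that the unit ball has measure one. Let $\beta\colon\R^D\to[0,1]$ be smooth and radial, supported in the unit ball, equal to $1$ on the ball of radius $1-1/D$, and with first and second derivatives bounded by $Cd^2$. Then $\int\beta\ge1/4$. Put $S=B+d$ and
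\[
\varphi(z)=\beta(\cdot-z)\in L^2(\R^D),\qquad \Phi(z)=\bigoplus_{\rho\in\{2^{-S},2^{1-S},\dots,2^S\}}\rho\,\varphi(z/\rho).
\]
The inner product $\ip{\Phi(z)}{\Phi(z')}$ depends only on $\norm{z-z'}$.

\begin{lemma}\label{lem:field}
\textup{(a)} The map $\Phi$ is $\poly$-Lipschitz.

Next, let $1\le t\le N$, and let $z_0,\dots,z_t\in\R^D$ have pairwise distances in $[2^{1-S},2^S]$. For real $c_0,\dots,c_t$ with sum zero, let $\norm c_*$ be the supremum of $\sum_sc_sf(z_s)$ over $1$-Lipschitz real functions $f$ on these points.

\textup{(b)} We have $\norm{\sum_sc_s\Phi(z_s)}\ge\norm c_*/\poly$.

\textup{(c)} If $\theta\le1/3$ and $\norm{o_s-o_{s'}}\le\theta\norm{z_s-z_{s'}}$ for all $s,s'$, then
\[
\Big|\,\Big\|\sum_sc_s\Phi(z_s+o_s)\Big\|-\Big\|\sum_sc_s\Phi(z_s)\Big\|\,\Big|\le\theta\cdot\poly\cdot\norm c_* .
\]
\end{lemma}

The proof is in Appendix~\ref{app:field}. Let $\psi\colon\R^D\to\R^d$ have independent centered Gaussian coordinates, each with covariance $\ip{\Phi(z)-\Phi(0)}{\Phi(z')-\Phi(0)}$. In particular $\psi(0)=0$. We use only the finitely many values $\psi(\Gamma x)$, $x\in\cX_B$, and draw them once, after the matrices. Define
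\begin{equation}\label{eq:F}
F(x)=\Gamma^\tp\Gamma x-\tfrac12\gamma^2e_1+\tfrac{\gamma}{\Lambda}\,\psi(\Gamma x),\qquad Tx=x-F(x)\qquad(x\in\cX_B).
\end{equation}
The conditional law of $F$ depends on the matrices only through the products $A_j^\tp A_j$.

\begin{lemma}\label{lem:valid}
With probability $1-o(1)$, the draw is regular and the following hold.
\begin{enumerate}
\item[\textup{(a)}] The map $T$ extends to a contraction in $\cT_d$.
\item[\textup{(b)}] If $x\in\cX_B$ and $\norm{F(x)}\le\varepsilon$, then $\dist(\nu,\R x)<d^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a regular draw. There are at most $2^{C(B+1)d}$ pairs of grid points. By Lemma~\ref{lem:field}(a), Gaussian tails and a union bound, with probability $1-o(1)$ all of them satisfy
\[
\norm{\psi(\Gamma x)-\psi(\Gamma x')}\le\poly\cdot\norm{\Gamma w}\le\Lambda^{1/2}\norm{\Gamma w},\qquad w=x-x'.
\]
Since $\gamma\norm w\le\norm{\Gamma w}$ and $\norm\Gamma\le1/4$, it follows that
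\begin{equation}\label{eq:mono}
\ip{F(x)-F(x')}{w}\ge\tfrac34\norm{\Gamma w}^2,\qquad \norm{F(x)-F(x')}\le\tfrac12\norm{\Gamma w}.
\end{equation}
Hence $\norm{Tx-Tx'}^2\le(1-\gamma^2)\norm w^2$. By Kirszbraun's theorem, $T$ extends to $\R^d$ with the same Lipschitz constant. Its fixed point has norm at most $\norm{T0}/(1-\sqrt{1-\gamma^2})\le1$. This proves (a).

Suppose $\norm{F(x)}\le\varepsilon=\gamma^3$. Taking $x'=0$ in \eqref{eq:mono} gives
\[
\tfrac34\norm{\Gamma x}^2\le(\gamma^3+\gamma^2/2)\norm x\le\tfrac34\gamma\norm{\Gamma x}.
\]
So $\norm{\Gamma x}\le\gamma$, whence $\norm{Ax}\le\Lambda^{-4}$ and $\norm{x-\ip x\nu\nu}\le d^5\Lambda^{-4}$. Taking the inner product of \eqref{eq:F} with $\nu$ gives $|\ip x\nu-\nu_1/2|\le\gamma+\Lambda^{-1/2}$. Thus $|\ip x\nu|\ge d^{-2}/4$, and $x/\ip x\nu$ is within $4d^7\Lambda^{-4}<d^{-3}$ of $\nu$.
\end{proof}

\section{From operator evaluations to matrix--vector products}\label{sec:reads}

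A \emph{read} of level $j$ is a query $v\mapsto A_j^\tp A_jv$. To read a subspace is to read a basis of it.

\subsection{Simulating the operator from reads}

\begin{definition}
A subspace $V$ \emph{covers} the points $x_0=0,x_1,\dots,x_t$ \emph{at level $j$} if every difference $w=x_s-x_{s'}$ satisfies $\dist(w,V)\le2\Lambda^2\norm{A_{<j}w}$.
\end{definition}

For $j\ge2$, this condition constrains only those differences that are approximate null vectors of the earlier levels. The next lemma says that the values of $F$ reveal almost nothing about $A_j$ beyond the reads of such a subspace.

Let $A_j^V=P_{A_jV}A_j$. If the columns of $Y$ are a basis of $V$ and $W=A_j^\tp A_j$, then
\[
(A_j^V)^\tp A_j^V=WY(Y^\tp WY)^\dagger Y^\tp W .
\]
So the law of $F$ with $A_j$ replaced by $A_j^V$ can be computed from the other matrices and the reads of $V$. For any matrices, the values of $F$ at distinct nonzero grid points have a nondegenerate Gaussian law, because the bumps at scale $2^{-S}$ are orthogonal.

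\begin{lemma}\label{lem:mask}
Fix a regular draw. Let $t\le N$, and let $V$ cover distinct points $x_0=0,x_1,\dots,x_t\in\cX_B$ at level $j$. Let $p$ be the density of $(F(x_1),\dots,F(x_t))$, with mean $\mu$ and covariance $\Sigma$. Let $p^V$ be the density when $A_j$ is replaced by $A_j^V$. Then
\[
\Big|\ln\frac{p(y)}{p^V(y)}\Big|\le\frac1{4N}\qquad\text{whenever}\qquad \norm{\Sigma^{-1/2}(y-\mu)}^2\le Nd^5 .
\]
\end{lemma}

\begin{proof}
The matrices $A_j^V-A_j$ and $(A_j^V)^\tp A_j^V-A_j^\tp A_j$ vanish on $V$, and their norms are at most $d$ and $d^2$. If $j=1$, all the points lie in $V$, so $p=p^V$.

Let $j\ge2$ and $z_s=\Gamma x_s$. These points satisfy the distance hypothesis of Lemma~\ref{lem:field}. Every difference $w$ satisfies $\dist(w,V)\le2\Lambda^2\norm{\Gamma w}/\gamma_{j-1}$. The replacement moves $z_s$ by a vector $o_s$ and the mean of $F(x_s)$ by a vector $f_s$, with $o_0=0$ and $f_0=0$. By \eqref{eq:scales}, with $\theta=2d^2/\Lambda$,
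\begin{align*}
\norm{o_s-o_{s'}}&\le\frac{2d\Lambda^2\gamma_j}{\gamma_{j-1}}\norm{z_s-z_{s'}}\le\theta\norm{z_s-z_{s'}},\\
\norm{f_s-f_{s'}}&\le\frac{2d^2\Lambda^2\gamma_j^2}{\gamma_{j-1}}\norm{z_s-z_{s'}}=\theta\,\frac\gamma\Lambda\norm{z_s-z_{s'}}.
\end{align*}
Given $c_1,\dots,c_t$, put $c_0=-\sum_{s\ge1}c_s$. Each coordinate of $\sum_{s\ge1}c_sF(x_s)$ has standard deviation $\frac\gamma\Lambda\norm{\sum_{s\ge0}c_s\Phi(z_s)}$. By Lemma~\ref{lem:field}(b,c), the replacement changes this by a relative amount at most $\poly/\Lambda$. It changes the mean by at most $\theta\frac\gamma\Lambda\norm c_*$, which is at most $\poly/\Lambda$ standard deviations by Lemma~\ref{lem:field}(b).

The coordinates are independent, so the new mean $\mu'$ and covariance $\Sigma'$ satisfy
\[
\norm{\Sigma^{-1/2}(\mu'-\mu)}\le\poly/\Lambda,\qquad \norm{\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I}\le\poly/\Lambda .
\]
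The dimension $td$ and the bound $Nd^5$ are $\poly$. The formula for a Gaussian density now gives $|\ln(p(y)/p^V(y))|\le\poly/\Lambda\le1/(4N)$.
\end{proof}

A \emph{strategy} is a deterministic rule, with no memory restriction, for making at most $N$ adaptive queries to $F$ in $\cX_B$. Its \emph{transcript} is the list of queries and answers.

\begin{lemma}[Simulation]\label{lem:sim}
Fix a level $j$ and a strategy. Let $V^{(1)}\subseteq V^{(2)}\subseteq\cdots$ be subspaces, where $V^{(t)}$ is determined by $x_1,\dots,x_t$ and the matrices $A_i$, $i\ne j$. Suppose that, for regular draws, $V^{(t)}$ covers $0,x_1,\dots,x_t$ at level $j$. Then there is a randomized simulator that knows the $A_i$, $i\ne j$, and answers the $t$-th query after reading only $V^{(t)}$ at level $j$, such that for every regular draw and every measurable set $E$ of transcripts,
\[
\Prob(\text{real transcript}\in E)\le2\,\Prob(\text{simulated transcript}\in E)+2^{-d^4}.
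\]
Both probabilities are conditional on the draw, and $E$ may depend on it.
\end{lemma}

\begin{proof}
A repeated query, or a query at $0$, has a known answer, so we omit such queries. The simulator samples the answer $y_t$ from its conditional law given $y_{<t}$, computed with $A_j$ replaced by $A_j^{V^{(t)}}$. The ratio of the real and simulated densities of a transcript is
\[
\prod_t\frac{p(y_{\le t})}{p^{V^{(t)}}(y_{\le t})}\cdot\frac{p^{V^{(t)}}(y_{<t})}{p(y_{<t})},
\]
where each density is taken at the query points of that transcript.

In the real run, subtract from each answer its conditional mean and divide by its conditional standard deviation. The resulting vectors are independent standard Gaussians. The sum of their squared norms up to time $t$ is the quantity $\norm{\Sigma^{-1/2}(y-\mu)}^2$ of Lemma~\ref{lem:mask}. So this quantity stays below $Nd^5$, except with probability at most $\Prob(\chi^2_{Nd}>Nd^5)\le2^{-d^4}$. In that case Lemma~\ref{lem:mask} bounds the product by $e^{1/2}<2$.
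\end{proof}

\subsection{What few reads can find}

In the next two lemmas, a \emph{procedure} chooses its reads adaptively. It may use randomness independent of the matrix being read. Both lemmas are proved in Appendix~\ref{app:reads}.

\begin{lemma}\label{lem:krylov}
Let $j<K$, let $r$ be an integer with $\sqrt n\le r\le n/100$, and let $J>0$. A procedure makes at most $r$ reads of level $j$, with span $V$. Consider the event that the singular values of $G_j$ lie in $[d^{-2},d]$ and some $w_1,\dots,w_k\in V$ satisfy
\[
\vol(w_1,\dots,w_k)>2^J\prod_{i=1}^k\big(d^9\norm{A_jw_i}\big).
\]
Its probability is at most $e^{Cr^3/n}\,2^{-2rJ}+2^{-d^4}$.
\end{lemma}

Thus $r$ reads produce only about $r^2/n$ independent approximate null vectors, although $\ker A_j$ has dimension $d-n$. At the last level even one such vector is out of reach, once it is required to lie in the kernel of the earlier levels.

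\begin{lemma}\label{lem:last}
Fix $A_{<K}$ of full row rank and let $\cN=\ker A_{<K}$. If a procedure makes at most $n_K/2$ reads of level $K$, with span $V\subseteq\cN$, then $\Prob(\dist(\nu,V)<d^{-3})\le3/d$.
\end{lemma}

\section{Composition across levels}\label{sec:compose}

\subsection{Read spaces and null volumes}

Let $X=(x_0=0,x_1,\dots,x_t)$ be a list of grid points.

\begin{definition}
The \emph{read space} $V_j(X)$ is built as follows. Start from $V=\{0\}$ and scan the pairs $(s,s')$ with $s'<s$ in lexicographic order. Whenever $w=x_s-x_{s'}$ satisfies $\dist(w,V)>\Lambda^2\norm{A_{j-1}w}$, replace $V$ by $V+\R w$.

The \emph{null volume} of $X$ at level $j$ is
\[
I_j(X)=\max\ \log\vol\Big(\frac{w_1}{\Lambda\norm{A_jw_1}},\dots,\frac{w_k}{\Lambda\norm{A_jw_k}}\Big),
\]
where the maximum is over $0\le k\le q$ and nonzero differences $w_i$ of points of $X$.
\end{definition}

The spaces $V_j(x_0,\dots,x_t)$ increase with $t$, cover the points at level $j$, and are constructed without using $A_j$. So Lemma~\ref{lem:sim} applies to them.

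\begin{lemma}\label{lem:volume}
\textup{(a)} If $I_j(X)<qb$, then $\dim V_{j+1}(X)<q$.

\textup{(b)} If every pair of points of $X$ occurs together in one of the lists $X_1,\dots,X_\ell$, then $I_j(X)\le\sum_iI_j(X_i)$.
\end{lemma}

\begin{proof}
(a) Otherwise, take the first $q$ vectors added to $V_{j+1}(X)$ and divide each by $\Lambda\norm{A_jw}$. Each is at distance more than $\Lambda$ from the span of its predecessors, so $I_j(X)>qb$.

(b) Assign each difference in a maximizing list to an $X_i$ in which it occurs. Volume is submultiplicative under this partition.
\end{proof}

\subsection{Memory cannot replace reads}

Fix the seed $\omega$ and run the algorithm on the random operator \eqref{eq:F}. For $\cJ\subseteq\{1,\dots,N\}$, let $X_\cJ$ consist of $0$ followed by the queries made at times in $\cJ$. Put
\[
J=b\,d^{1-\delta/2},\qquad\text{so that}\qquad m^2J\le b\,d^{1-5\delta/18}<qb .
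\]

\begin{proposition}\label{prop:advice}
With probability $1-o(1)$, the following holds for every $j<K$ and every union $\cJ$ of at most $2^K$ time intervals:
\begin{equation}\label{eq:implication}
\dim V_j(X_\cJ)\le q\quad\Longrightarrow\quad I_j(X_\cJ)\le J .
\end{equation}
\end{proposition}

\begin{proof}
Fix $j$. A \emph{test} consists of at most $2^K$ disjoint time intervals, a memory state for the start of each, and a list of $k\le q$ pairs of times from these intervals or $\{0\}$. A test defines a strategy: run the maps $Q_t,U_t$ on each interval, starting from the specified state. Let $X$ be the resulting list of queries, with $x_0=0$, and let $w_1,\dots,w_k$ be the specified differences. The test \emph{fails} if the draw is regular, $\dim V_j(X)\le q$, and
\[
\vol(w_1,\dots,w_k)>2^J\prod_i\big(\Lambda\norm{A_jw_i}\big).
\]
If a regular draw violates \eqref{eq:implication}, then some test using the actual memory states fails.

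Fix a test and the matrices $A_i$, $i\ne j$. Run the simulator of Lemma~\ref{lem:sim} with the read spaces $V_j$, stopping it if it needs more than $q$ reads. If it finishes, also read $w_1,\dots,w_k$. This is a procedure with at most $r=2q$ reads. Since $\Lambda\ge d^9$, Lemmas~\ref{lem:sim} and~\ref{lem:krylov} show that the test fails with probability at most
\[
2e^{Cq^3/n}\,2^{-4qJ}+3\cdot2^{-d^4}\le2^{-b\,d^{2-3\delta/4}}.
\]
Here we used $qJ\ge b\,d^{2-3\delta/4}$, $q^3/n\le CKd^{2-3\delta/4}$, $K=o(b)$ and $b\le d$.

We have $2^KM\le12\cdot4^Kb\,d^{2-\delta}\le12b\,d^{2-9\delta/10}$. So the logarithm of the number of tests is at most
\[
2^KM+C(2^K+q)\log(N+1)\le13\,b\,d^{2-9\delta/10}.
\]
A union bound over tests and levels, together with Lemma~\ref{lem:regular}, completes the proof.
\end{proof}

\begin{proposition}\label{prop:induction}
On the event of Proposition~\ref{prop:advice}, $\dim V_K(X_{\{1,\dots,N\}})\le q$.
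\end{proposition}

\begin{proof}
We prove by induction on $j\le K$ that $\dim V_j(X_\cJ)\le q$ whenever $\cJ$ is a union of at most $2^{K-j}$ intervals, each of length at most $m^{j-1}$. For $j=1$ there are at most $2^{K-1}\le q$ queries, and the claim is clear.

Assume the claim for some $j<K$. Let $\cJ$ be a union of at most $2^{K-j-1}$ intervals of length at most $m^j$. Cut each interval into $m$ pieces of length at most $m^{j-1}$, some possibly empty, and let $\cJ_a$ be the union of the $a$-th pieces. The induction hypothesis applies to each $\cJ_a\cup\cJ_{a'}$. Hence \eqref{eq:implication} gives $I_j(X_{\cJ_a\cup\cJ_{a'}})\le J$.

Every pair of points of $X_\cJ$ occurs in one of these at most $m^2$ lists. By Lemma~\ref{lem:volume}, $I_j(X_\cJ)\le m^2J<qb$, and therefore $\dim V_{j+1}(X_\cJ)<q$. This completes the induction. The case $j=K$ is the proposition, since $N\le m^{K-1}$.
\end{proof}

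\subsection{Proof of Theorem~\ref{thm:main}}

Keep $\omega$ fixed and let $\cN=\ker A_{<K}$. For a regular draw, $\dist(w,\cN)\le d^5\norm{A_{<K}w}$ for all $w$. Also, $\dist(w,P_\cN V)\le\dist(w,\cN)+\dist(w,V)$ for every subspace $V$. Hence the spaces
\[
V^{(t)}=P_\cN V_K(x_0,\dots,x_t)\subseteq\cN
\]
cover the queries at level $K$.

Apply Lemma~\ref{lem:sim} to the whole run with these spaces, and let $E$ be the event
\[
\dim V_K(X_{\{1,\dots,N\}})\le q\qquad\text{and}\qquad\dist(\nu,\R x_N)<d^{-3}.
\]
Stop the simulator if it needs more than $q$ reads, and otherwise add the read $P_\cN x_N$. Because $\nu\in\cN$, on $E$ the span of these at most $q+1$ reads is at distance less than $d^{-3}$ from $\nu$. By Lemma~\ref{lem:last}, the simulated run has $E$ with probability at most $3/d$. So the probability that the draw is regular and the real run has $E$ is at most $6/d+2^{-d^4}$.

Call $F$ \emph{valid} if the conclusions of Lemma~\ref{lem:valid} hold. If $F$ is valid, the event of Proposition~\ref{prop:advice} occurs and the algorithm succeeds, then $E$ holds, by Proposition~\ref{prop:induction} and Lemma~\ref{lem:valid}(b). Thus
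\[
\Prob(F\text{ is valid and the algorithm succeeds})=o(1),
\]
uniformly in $\omega$. Average over $\omega$. Since $F$ is valid with probability $1-o(1)$, there is a valid $F$ on which the success probability over $\omega$ is at most $1/10$. Its extension from Lemma~\ref{lem:valid}(a) is the required contraction. \qed

\paragraph{Connection to prior work.}
Cutting time into intervals and guessing the memory state at the start of each goes back to Borodin and Cook \cite{BC}. Approximate null vectors of a hidden matrix are the scarce resource in \cite{MSSV}, and Blanchard \cite{Blanchard} nests such constraints so that their costs multiply. Multiscale quadratics with a multiplicative cost per scale were studied in \cite{Kelner}. Our analysis of reads starts from the Gaussian conditioning argument of Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW}. Lemma~\ref{lem:field}(b) is a form of local nondeterminism \cite{Pitt}. The new step is to use a random field to enforce the nesting inside a single fixed nonexpansive operator, and to pass from level to level through null volumes.

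\section{Conclusion}

The optimality theory of \cite{ParkRyu,YRG,YG} concerns dimensions at least proportional to the number of evaluations. Theorem~\ref{thm:main} shows that a qualitative form of that optimality survives in much smaller dimension when memory is limited. Adaptivity, randomization and free computation do not enlarge the range $1/\varepsilon\le d^{O(1)}$ of accuracies reachable with polynomially many evaluations. To leave that range, a method must store essentially a full matrix at the working precision.

Three questions are not settled here. Our lower bound is $d^{\Omega(\log\kappa)}$ while OHM uses $O(d^\kappa)$ evaluations, so the true exponent is open. The proof uses the bound on the precision of the queries, because the masking field has finitely many scales. Finally, the field is not a gradient, so the theorem does not give a superpolynomial bound for convex minimization.

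\begin{thebibliography}{99}\small
\bibitem{Blanchard} M.~Blanchard. Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. \emph{FOCS}, 2024.
\bibitem{BZJ} M.~Blanchard, J.~Zhang, and P.~Jaillet. Quadratic memory is necessary for optimal query complexity in convex optimization: Center-of-mass is Pareto-optimal. \emph{COLT}, 2023.
\bibitem{BC} A.~Borodin and S.~Cook. A time-space tradeoff for sorting on a general sequential model of computation. \emph{SIAM Journal on Computing}, 11(2), 1982.
\bibitem{BHSW} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
\bibitem{CLY} X.~Chen, Y.~Li, and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. arXiv:2403.19911, 2024.
\bibitem{ChenPeng} X.~Chen and B.~Peng. Memory-query tradeoffs for randomized convex optimization. \em{FOCS}, \normalfont 2023.
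\bibitem{DFZ} C.~Daskalakis, G.~Farina, and B.~H. Zhang. Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$. arXiv:2607.23863, 2026.
\bibitem{DS} K.~R. Davidson and S.~J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, volume 1, 2001.
\bibitem{Fearnley} J.~Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.
\bibitem{HLSW} S.~Haslebacher, J.~Lill, P.~Schnider, and S.~Weber. Query-efficient fixpoints of $\ell_p$-contractions. \emph{FOCS}, 2025.
\bibitem{HKS} Z.~Huang, L.~Khachiyan, and K.~Sikorski. Approximating fixed points of weakly contracting mappings. \emph{Journal of Complexity}, 15(2), 1999.
\bibitem{Kelner} J.~Kelner, A.~Marsden, V.~Sharan, A.~Sidford, G.~Valiant, and H.~Yuan. Big-step-little-step: Efficient gradient methods for objectives with multiple scales. \emph{COLT}, 2022.
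\bibitem{Kim} D.~Kim. Accelerated proximal point method for maximally monotone operators. \emph{Mathematical Programming}, 190, 2021.
\bibitem{Lieder} F.~Lieder. On the convergence rate of the Halpern-iteration. \emph{Optimization Letters}, 15(2), 2021.
\bibitem{MSSV} A.~Marsden, V.~Sharan, A.~Sidford, and G.~Valiant. Efficient convex optimization requires superlinear memory. \emph{COLT}, 2022.
\bibitem{ParkRyu} J.~Park and E.~K. Ryu. Exact optimal accelerated complexity for fixed-point iterations. \emph{ICML}, 2022.
\bibitem{Pitt} L.~D. Pitt. Local times for Gaussian vector fields. \emph{Indiana University Mathematics Journal}, 27(2), 1978.
\bibitem{Lp} Polynomial-time fixed-point computation in every fixed $\ell_p$ norm. arXiv:2612.20066, 2026.
\bibitem{SST} A.~Sankar, D.~A. Spielman, and S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. \emph{SIAM Journal on Matrix Analysis and Applications}, 28(2), 2006.
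\bibitem{STW} K.~Sikorski, C.~W. Tsay, and H.~Wo\'zniakowski. An ellipsoid algorithm for the computation of fixed points. \emph{Journal of Complexity}, 9(1), 1993.
\bibitem{WS} B.~Woodworth and N.~Srebro. Open problem: The oracle complexity of convex optimization with limited memory. \emph{COLT}, 2019.
\bibitem{YG} T.~Yoon and B.~Grimmer. A theory of composition and duality of extremal optimal fixed-point algorithms. arXiv:2605.02231, 2026.
\bibitem{YRG} T.~Yoon, E.~K. Ryu, and B.~Grimmer. H-invariance theory: A complete characterization of minimax optimal fixed-point algorithms. arXiv:2511.14915, 2025.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:field}}\label{app:field}

(a) The support of $\beta$ has measure at most one. So the derivative $\varphi'$ is bounded by $Cd^2$ and is $Cd^2$-Lipschitz. Each of the $2S+1\le\poly$ components of $\Phi$ is therefore $Cd^2$-Lipschitz.

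(b) Take a minimum spanning tree of $z_0,\dots,z_t$. Deleting an edge $e$ of length $\ell_e$ leaves two groups of points at distance at least $\ell_e$ from each other. Let $a_e$ be the sum of $c$ over one group. Summation by parts along the tree gives $\norm c_*\le\sum_e|a_e|\ell_e$. Choose $e$ with $|a_e|\ell_e\ge\norm c_*/t$, and a scale $\rho\in(\ell_e/4,\ell_e/2]$.

Let $u$ be the indicator of the union of the unit balls centered at $z_s/\rho$, over that group. Then $\norm u_{L^2}\le\sqrt{t+1}$. The inner product $\ip u{\varphi(z_s/\rho)}$ equals $\int\beta$ on that group and $0$ on the other. Hence
\[
\Big\|\sum_sc_s\Phi(z_s)\Big\|\ge\frac{\rho|a_e|}{4\sqrt{t+1}}\ge\frac{\norm c_*}{16\,t\sqrt{t+1}} .
\]

(c) By the triangle inequality over scales, it suffices to treat one scale $\rho$. Join $s$ and $s'$ when $\norm{z_s-z_{s'}}<3\rho$. Points in different connected components are at least $2\rho$ apart, both before and after the perturbation, so their bumps are orthogonal. Neither norm changes if we give each component its own copy of $L^2$. We may then translate each perturbed component separately.

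Subtract from the vectors $o_s$ of each component one of its members. A component has diameter at most $3t\rho$, so now $\norm{o_s}\le3\theta t\rho$. In the copy of $L^2$ belonging to $s$, set
\[
\Delta_s=\rho\,\varphi\Big(\frac{z_s+o_s}\rho\Big)-\rho\,\varphi\Big(\frac{z_s}\rho\Big)=\int_0^1\varphi'\Big(\frac{z_s+\tau o_s}\rho\Big)o_s\,d\tau .
\]
For $s,s'$ in the same component,
\[
\norm{\Delta_s-\Delta_{s'}}\le Cd^2\Big(\norm{o_s-o_{s'}}+\frac{\norm{z_s-z_{s'}}}\rho\norm{o_s}\Big)\le Cd^2\theta t\norm{z_s-z_{s'}}.
\]
The final bound also holds across components, because $\norm{\Delta_s}\le Cd^2\theta t\rho$ and $\norm{z_s-z_{s'}}\ge3\rho$. Pairing with unit vectors and using the definition of $\norm c_*$ gives $\norm{\sum_sc_s\Delta_s}\le Cd^2\theta t\norm c_*$, as required. \qed

\section{Proofs of Lemmas~\ref{lem:krylov} and~\ref{lem:last}}\label{app:reads}

We begin with two facts about Gaussians. The first is the conditioning argument of \cite{BHSW}.

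\begin{lemma}\label{lem:expose}
Let $G$ be standard Gaussian with $\ell$ rows and at least $\ell$ columns. A procedure adaptively chooses orthonormal $v_1,v_2,\dots$ and observes $Gv_i$ and $G^\tp Gv_i$. For $k<\ell$, let $E_k$ be the span of $v_1,\dots,v_k$, and let $G'=P_{(GE_k)^\perp}G|_{E_k^\perp}$. Given the first $k$ observations and the procedure's randomness, $G'\colon E_k^\perp\to(GE_k)^\perp$ is standard Gaussian. In particular, for $v=v_{k+1}$,
\[
G'^\tp G'v=\chi^2v+\chi\zeta ,
\]
where $\chi^2=\norm{G'v}^2$ has law $\chi^2_{\ell-k}$, and $\zeta$ is an independent standard Gaussian vector in $E_{k+1}^\perp$.
\end{lemma}

\begin{proof}
We use induction on $k$. The first $k$ observations are equivalent to knowing $G$ on $E_k$ and $G^\tp$ on $GE_k$, that is, all blocks except $G'$. The next observation reveals exactly the column $G'v$ and the row $u^\tp G'$, where $u=G'v/\chi$. By rotation invariance, given this column, the rest of the row and the remaining block are independent and standard Gaussian.
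\end{proof}

\begin{lemma}\label{lem:moments}
Let $\sqrt n\le r\le n/100$ and $k,k'\in[n-2r,n]$. Let $\alpha\in[0,1]$ and $\norm y^2=1-\alpha$. Let $\zeta$ be standard Gaussian in a $k$-dimensional subspace, which need not contain $y$. Let $\chi>0$ be either the constant $\sqrt n$, or independent of $\zeta$ with $\chi^2\sim\chi^2_{k'}$. Then $Z=\norm{y+\sqrt\alpha\,\zeta/\chi}^2$ satisfies
\[
\E Z^{\pm p}\le e^{Cr^2/n}\qquad(p=1,\dots,4r).
\]
\end{lemma}

\begin{proof}
The formulas for chi-squared moments give $\E(\chi^2_k/n)^{\pm p}\le e^{Cr^2/n}$, and likewise for $k'$.

First let $\chi=\sqrt n$. For $u<1$ put $z=u(1-\alpha)/(1-u\alpha)$, so that $(1-u\alpha)(1-z)=1-u$. Gaussian integration gives
\[
\E e^{nuZ/2}\le(1-u\alpha)^{-k/2}e^{nz/2}.
\]
Equality holds if $y$ lies in the subspace, and a component of $y$ outside it only lowers the left side. Since $e^z\le(1-z)^{-1}$, the right side is at most $(1-u)^{-n/2}$ for $u\ge0$, and at most $(1-u)^{-k/2}$ for $u\le0$.

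The first bound, with $u=2p/n$ and $Z^p\le e^{p(Z-1)}$, gives $\E Z^p\le e^{2p^2/n}$. The second bound, with $Z^{-p}=\frac1{(p-1)!}\int_0^\infty t^{p-1}e^{-tZ}\,dt$, gives $\E Z^{-p}\le\E(\chi_k^2/n)^{-p}$.

If $\chi$ is random, condition on it and put $\sigma=1-\alpha+\alpha n/\chi^2$. Then $Z/\sigma$ has the form just treated. Since $\sigma$ lies between $1$ and $n/\chi^2$, we have $\E\sigma^{\pm p}\le1+e^{Cr^2/n}$. This suffices because $r^2\ge n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:krylov}]
Write $A_j=GR$ and $W=G^\tp G$. Let $O$ be the Haar orthogonal matrix whose first $n$ rows form $R$.

\emph{Step 1: sampling the rotation.}
A read $v$ can be answered by computing $Ov$, applying $W$ to its first $n$ coordinates $Rv$, and computing $O^\tp(WRv,0)$. We sample $O$ only as needed. At each moment $O$ is known on some subspace, with image $\mathcal Z$, and is conditionally Haar between the orthogonal complements.

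A new forward evaluation thus requires a uniform unit vector in $\mathcal Z^\perp$. We generate it by projecting and normalizing the next unused column of a $d\times r$ standard Gaussian matrix $\Xi$, independent of $G$. Evaluations of $O^\tp$, and the final completion of $O$, use separate randomness.

Split $\Xi$ into its first $n$ rows $\Xi_1$ and the remaining rows $\Xi_2$. Given $\Xi$, the applications of $W$ form a procedure as in Lemma~\ref{lem:expose}. Pad it to $r$ orthonormal queries, with spans $E_0\subset\dots\subset E_r\subset\R^n$. By construction,
\begin{equation}\label{eq:span}
OV\subseteq\{(\Xi_1c+Wv,\ \Xi_2c):c\in\R^r,\ v\in E_r\}.
\end{equation}

\emph{Step 2: a determinant potential.}
Let $\Pi_k=G^\tp P_{(GE_k)^\perp}G^{-\tp}$. This is the projection onto $E_k^\perp$ along $WE_k$. Define
\[
X_k=\frac{\Pi_k\Xi_1}{\sqrt n},\qquad \Psi_k=\frac{\det(I+X_k^\tp X_k)^2}{4^r\det(X_k^\tp X_k)}=\prod_{i=1}^r\frac{(1+\lambda_i)^2}{4\lambda_i},
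\]
where the $\lambda_i$ are the eigenvalues of $X_k^\tp X_k$. Every factor in the product is at least $1$. We claim that
\begin{equation}\label{eq:potential}
\E\,\Psi_r^{\,r}\le e^{Cr^3/n}.
\end{equation}

Let $g_1,\dots,g_r$ be the columns of $X_0$. Hadamard's inequality gives
\[
\Psi_0\le\prod_{i=1}^r\Big(\frac{1+\norm{g_i}^2}2\Big)^2\dist\big(g_i,\operatorname{span}(g_1,\dots,g_{i-1})\big)^{-2}.
\]
Given the earlier columns, $(1+\norm{g_i}^2)/2$ and the squared distance have the form in Lemma~\ref{lem:moments}, with $\alpha=1/2$ and $\alpha=1$. Cauchy--Schwarz and successive conditioning give $\E\Psi_0^r\le e^{Cr^3/n}$.

Now condition on the history before the query $v=v_{k+1}$. By Lemma~\ref{lem:expose}, $\Pi_kWv=G'^\tp G'v=\chi^2v+\chi\zeta$. The map $\Pi_{k+1}$ is $\Pi_k$ followed by the projection onto $E_{k+1}^\perp$ along this vector. Hence
\[
X_{k+1}=\big(I-vv^\tp-\chi^{-1}\zeta v^\tp\big)X_k .
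\]
The ratio $Z=\det(X_{k+1}^\tp X_{k+1})/\det(X_k^\tp X_k)$ is unchanged if $X_k$ is multiplied on the right by an invertible matrix. So we may assume that $X_k$ has orthonormal columns and that $v^\tp X_k=\sqrt\alpha\,e_1^\tp$, with $\alpha\in[0,1]$. Then only the first column changes. It becomes $y-\sqrt\alpha\,\zeta/\chi$, where $\norm y^2=1-\alpha$ and $y$ is orthogonal to the other columns. Therefore
\[
Z=\norm{y-\sqrt\alpha\,P\zeta/\chi}^2,
\]
where $P$ projects orthogonally off the other $r-1$ columns. Those columns lie in $E_{k+1}^\perp$. So $P\zeta$ is standard Gaussian in dimension $n-k-r$, and Lemma~\ref{lem:moments} applies to $Z$. In particular, $X_{k+1}$ has full column rank almost surely.

Repeat this argument for $X_k$ stacked on the $r\times r$ identity, padding $v$ and $\zeta$ with zeros and dropping the projection $P$. It shows that
\[
\frac{\det(I+X_{k+1}^\tp X_{k+1})}{\det(I+X_k^\tp X_k)}\le Z'
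\]
for another variable $Z'$ of the form in Lemma~\ref{lem:moments}. By Cauchy--Schwarz, the conditional expectation of $(\Psi_{k+1}/\Psi_k)^r$ is at most $(\E Z'^{4r}\,\E Z^{-2r})^{1/2}\le e^{Cr^2/n}$. Iterating over the $r$ queries proves \eqref{eq:potential}.

\emph{Step 3: from the potential to volumes.}
By Markov's inequality and a Gaussian tail bound, $\Psi_r\le2^{2J}$ and $\norm{\Xi_2}\le d^3$, except with probability at most $e^{Cr^3/n}2^{-2rJ}+2^{-d^4}$. Assume these two bounds, and that the singular values of $G$ lie in $[d^{-2},d]$. Then $\norm{\Pi_r}\le d^3$.

For $w\in V$, write $Ow$ as in \eqref{eq:span}. Then $\Pi_rRw=\sqrt n\,X_rc$, so
\[
Ow=(Rw,\ \Theta Rw),\qquad \Theta=n^{-1/2}\,\Xi_2X_r^\dagger\Pi_r .
\]
The matrix $\Theta$ has rank at most $r$. In a suitable order, its nonzero squared singular values are at most $d^{12}/\lambda_i$, where the $\lambda_i$ are the eigenvalues of $X_r^\tp X_r$. We have $1+d^{12}/\lambda\le4d^{12}(1+\lambda)^2/(4\lambda)$. So the map $z\mapsto(z,\Theta z)$ expands $k$-dimensional volume by at most $(2d^6)^k\Psi_r^{1/2}$. Finally $\norm{Rw}\le d^2\norm{A_jw}$, and hence
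\[
\vol(w_1,\dots,w_k)\le(2d^8)^k\,2^J\prod_i\norm{A_jw_i}
\]
for all $w_1,\dots,w_k\in V$. Since $2d^8\le d^9$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:last}]
Put $\ell=n_K$. Since $\dim\cN=\ell+1$, the matrix $G=A_K|_\cN$ is $\ell\times(\ell+1)$ standard Gaussian. It is independent of $A_K|_{\cN^\perp}$, which we give to the procedure. Reads in $\cN$ can then be computed from the observations in Lemma~\ref{lem:expose}. Pad them to $k=\lfloor\ell/2\rfloor$ orthonormal queries; this can only decrease $\dist(\nu,V)$.

In orthonormal bases adapted to $V$ and $GV$,
\[
G=\begin{bmatrix}G_{11}&G_{12}\\0&G'\end{bmatrix}.
\]
The vector of signed maximal minors of $G$ is $\pm\det(GG^\tp)^{1/2}\nu$. A minor that omits one of the last $\ell+1-k$ columns is $\det G_{11}$ times a maximal minor of $G'$. By the Cauchy--Binet formula,
\[
\dist(\nu,V)^2=\frac{(\det G_{11})^2\det(G'G'^\tp)}{\det(GG^\tp)} .
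\]
By Lemma~\ref{lem:expose}, $(\det G_{11})^2$ is a product of independent chi-squared variables with $\ell-k+1,\dots,\ell$ degrees of freedom. Independently, $\det(G'G'^\tp)$ is such a product with $2,\dots,\ell+1-k$ degrees of freedom. So the numerator has the law of $\chi_2^2\,Y$, where
\[
\E\,Y^{-1}=\frac1{(\ell-2)!\,(\ell-1-k)}\le\frac1{(\ell-2)!}.
\]
The denominator has mean $(\ell+1)!$. Each of the events $\chi^2_2<1/d$, $Y<(\ell-2)!/d$ and $\det(GG^\tp)>d\,(\ell+1)!$ has probability at most $1/d$. Outside their union, $\dist(\nu,V)^2\ge d^{-3}(\ell+1)^{-3}\ge d^{-6}$.
\end{proof}

\end{document}
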